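# Exact asymptotics for integer hulls and convex lattice polytopes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex body $K\subset\mathbb R^d$, the number of $k$-faces of the integer hull of $rK$, divided by $r^{d(d-1)/(d+1)}$, converges to a constant times the affine surface area of $K$. For the disc this proves a conjecture of Balog and Bárány. We compute the planar constants and deduce that the integer hull of $\{xy\ge N\}$ has $(0.2308\ldots+o(1))N^{1/3}\log N$ vertices. In every dimension we also find the asymptotics of the logarithm of the number of lattice polytopes in $rK$, and of their largest number of vertices. Almost all of these polytopes are close to a convex subset of maximal affine surface area.

## 1. Introduction

Throughout, $d\ge2$, $n=d-1$ and $\alpha=d(d-1)/(d+1)$. The integer hull of $K\subset\mathbb R^d$ is $I(K)=\operatorname{conv}(K\cap\mathbb Z^d)$, and $f_k$ counts $k$-dimensional faces. For a convex body $K$ with generalized Gauss curvature $\kappa$, let $\Omega_K$ be the measure $\kappa^{1/(d+1)}dS$ on $\partial K$. Its total mass $\operatorname{as}(K)$ is the affine surface area.

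### Previous results

*Integer hulls.* Balog and Bárány [BB1] proved $f_0(I(rB^2))\asymp r^{2/3}$. Balog and Deshouillers [BD] showed that averages of $r^{-2/3}f_0(I(rB^2))$ over $r$ tend to $3.453\ldots$. Convergence without averaging is conjectured in [BB2]. Bárány and Larman [BL] proved $f_k(I(rB^d))\asymp r^\alpha$, by a method that also covers sufficiently smooth bodies.

For the region $xy\ge N$, Alcántara, Blanco, Criado and Santos [ABCS] proved $f_0\ll N^{1/3}\log N$. Balog and Bárány [BB2] proved the matching lower bound and found the same order for the missed area.

For random polytopes, exact asymptotics for the expected number of vertices are known in every convex body (Schütt [Sc]). The analogy between integer hulls and random polytopes is described in [BB2] as a guiding principle rather than a rigorous statement.

*All lattice polytopes in $rK$.* In the plane, their logarithmic number, limit shape and large deviations were found by Bárány, Vershik, Sinai and Vershik–Zeitouni; see [Ba1] and the survey [Ba2]. Their maximal number of vertices was found by Bárány and Prodromou [BP]. For $d\ge3$, the known results give the order of magnitude $r^\alpha$ for both quantities [An, BV, BL], and limit theorems for the subclass of zonotopes [BBL].

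### New results

A *grid* $L$ is a translate of a full-rank lattice. Let $\rho$ be its covering radius, and put
$$\delta=(\det L)^{1/(d+1)},\qquad K_L=\operatorname{conv}(K\cap L).$$
A sequence of grids is *fine* if $\rho/\delta\to0$. Since $\det L\ll\rho^d$, this forces $\delta\to0$. Translates of $r^{-1}\mathbb Z^d$ with $r\to\infty$ are fine, and have $\delta^{-n}=r^\alpha$.

**Theorem 1.** For $0\le k\le d-1$ there is a constant $c_{d,k}\in(0,\infty)$ such that, for every convex body $K$ and every fine sequence of grids,
$$\delta^nf_k(K_L)\to c_{d,k}\operatorname{as}(K).$$
If a mass $\delta^n$ is placed at any one point of each $k$-face, the resulting measures converge weakly to $c_{d,k}\Omega_K$. In particular, uniformly in $z\in\mathbb R^d$,
$$f_k(I(rK+z))=(c_{d,k}\operatorname{as}(K)+o(1))\,r^\alpha .$$

No smoothness is assumed. Fineness cannot be weakened to $\rho=O(\delta)$. Indeed, for a large constant $M$, the grids $\varepsilon\mathbb Z^n\times\varepsilon^2M^{-d-1}\mathbb Z$ give only $O(\varepsilon^{-n})=O(M^{-n}\delta^{-n})$ vertices.

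**Theorem 2.** There is a constant $m_d\in(0,\infty)$ such that, if $\partial K$ is $C^2$ with positive curvature, then
$$\operatorname{vol}(rK\setminus I(rK))\sim m_d\operatorname{as}(K)\,r^\alpha .$$
In the plane, with $\mathrm B$ the beta function,
$$c_{2,0}=\frac{36}{5\pi^2}\int_1^2\!\!\int_0^1\frac{dv\,du}{(u^2-v^2)^{2/3}}=0.5496\ldots,\qquad m_2=\frac{27}{10\pi^2}\mathrm B(\tfrac12,\tfrac13)=1.1507\ldots$$

Thus $r^{-2/3}f_0(I(rB^2))\to2\pi c_{2,0}=3.453\ldots$, in agreement with the average in [BD].

Let $\mathcal H_N^d=\{x\in\mathbb R_{>0}^d:x_1\cdots x_d\ge N\}$. As in [BB2], put $N_1=\lfloor N^{1/3}\rfloor$, $N_2=\lceil N/N_1\rceil$, $Q_N=\mathcal H_N^2\cap[1,N_2]^2$ and $A_N=\operatorname{Area}(Q_N\setminus I(Q_N))$.

**Theorem 3.** As $N\to\infty$,
$$f_0(I(\mathcal H_N^d))\sim\frac{d^{1/(d+1)}c_{d,0}}{(d+1)^{d-1}(d-1)!}\,N^{\frac{d-1}{d+1}}(\log N)^{d-1},\qquad A_N\sim\frac{2^{1/3}m_2}{3}N^{1/3}\log N .$$
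For $d=2$ the two constants are $0.2308\ldots$ and $0.4832\ldots$.

Let $\mathcal P_r(K)$ be the set of polytopes contained in $K$ with vertices in $r^{-1}\mathbb Z^d$. Let $A(K)$ be the maximum of $\operatorname{as}(C)$ over convex bodies $C\subset K$.

**Theorem 4.** There are constants $s_d,j_d\in(0,\infty)$ such that, for every convex body $K$,
$$\log\#\mathcal P_r(K)\sim s_dA(K)\,r^\alpha,\qquad \max_{P\in\mathcal P_r(K)}f_0(P)\sim j_dA(K)\,r^\alpha .$$
For every $\varepsilon>0$ there is $c>0$ such that, for large $r$, all but a fraction $e^{-cr^\alpha}$ of $\mathcal P_r(K)$ lies within Hausdorff distance $\varepsilon$ of the set of bodies $C\subset K$ with $\operatorname{as}(C)=A(K)$.

A limit shape therefore exists whenever the maximizer is unique. For an ellipsoid $K$ it is $K$ itself, by the affine isoperimetric inequality. Proposition 11 gives the underlying large deviation principle. We do not prove uniqueness of the maximizer for general $K$, and we obtain no rates of convergence.

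### Method

Near a typical boundary point we rescale $K$ to a paraboloid, as is done for random polytopes [CSY]. Moving the point acts on the rescaled grid by unipotent affine maps that preserve the paraboloid. These maps have no fixed point, so Ratner's theorem forces the grid to equidistribute. The use of Ratner's theorem on the space of grids follows Elkies and McMullen [EM]. A localized form of Andrews' argument controls degenerate faces.

For Theorem 4, we plant copies of near-optimal configurations on a paraboloid along almost all of the curved part of $\partial K$.

## 2. Tools and notation

Write points as $(x,y)\in\mathbb R^n\times\mathbb R$, and let $\pi(x,y)=x$. For subsets of hyperplanes, $|\cdot|$ is $n$-dimensional volume. Put
$$U_p(x,y)=(x,y-p\cdot x),\qquad b_t(x,y)=(x/t,\,y/t^2),\qquad a_R(x,y)=(x/R,\,R^ny).$$
Let $X_0$ and $X$ be the spaces of lattices and of grids of determinant one. They are homogeneous under $\mathrm{SL}_d(\mathbb R)$ and $G=\mathrm{SL}_d(\mathbb R)\ltimes\mathbb R^d$, with invariant probability measures $\mu_0$ and $\mu$. The projection $X\to X_0$ is proper.

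Besides classical geometry of numbers, we use the following results.

**(T1)** [An, BL] An $m$-dimensional lattice polytope of volume $V$, measured relative to the lattice, has $O_m(V^{(m-1)/(m+1)})$ faces of each dimension.

**(T2)** [BV] Up to affine automorphisms of $\mathbb Z^d$, there are at most $\exp O_d(V^{n/(d+1)})$ full-dimensional lattice polytopes of volume at most $V$.

**(T3)** (Howe–Moore) The action of $\mathrm{SL}_d(\mathbb R)$ on $(X_0,\mu_0)$ is mixing. In particular, unbounded subgroups act ergodically.

**(T4)** [KM1] For $\phi\in C_c(X_0)$, we have $\int_{[0,1]^n}\phi(a_RU_\xi\Gamma)\,d\xi\to\mu_0(\phi)$ as $R\to\infty$, uniformly for $\Gamma$ in compact sets.

**(T5)** [Ra] An ergodic invariant probability measure for a unipotent one-parameter subgroup of $G$ acting on $X$ is concentrated on a single orbit of the stabilizer of the measure.

### Charts

A *chart* of $K$ is a choice of coordinates together with an open convex set $D$ such that $\overline D\subset\operatorname{int}\pi K$. Let $f$ be the convex function whose graph is the lower boundary of $K$. Finitely many such graphs over sets $D$ cover $\partial K$.

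By Alexandrov's theorem, at almost every $x$ there is a positive semidefinite matrix $H=H(x)$ with
$$\begin{aligned}f(x+\xi)&=f(x)+\nabla f(x)\cdot\xi+\tfrac12H\xi\cdot\xi+o(|\xi|^2),\\ \partial f(x+\xi)&=\nabla f(x)+H\xi+o(|\xi|).\end{aligned}\tag{1}$$
Split these points of $D$ into $D_+=\{\det H>0\}$ and $D_0=\{\det H=0\}$. By the area formula, $\nabla f(D_0)$ is null, and $\nabla f$ sends Lebesgue measure on $D_+$ to an absolutely continuous measure. On the graph,
$$d\Omega_K=J(x)\,dx,\qquad J=(\det H)^{1/(d+1)}.$$

Define $T_{x,t}(z)=b_tU_{\nabla f(x)}\big(z-(x,f(x))\big)$. For $x\in D_+$, as $t\to0$,
$$T_{x,t}K\to\Pi_H:=\{(\xi,y):y\ge\tfrac12H\xi\cdot\xi\}$$
locally in the Hausdorff sense. Write $\Pi=\Pi_{\mathrm{Id}}$. The map
$$(\xi,y)\mapsto(J^{-1/2}H^{1/2}\xi,\ J^{-1}y)\tag{2}$$
has determinant one, sends $\Pi_H$ to $\Pi$, and multiplies horizontal volumes by $J$.

### Dual vectors

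Let $L^*$ be the dual of the lattice underlying $L$, with successive minima $\lambda_1\le\dots\le\lambda_d$. Put $\eta=\rho/\delta$. For nonzero $w\in L^*$, the grid lies on parallel hyperplanes spaced $1/|w|$ apart. This and Minkowski's second theorem give
$$\lambda_1\ge\frac1{2\rho},\qquad \lambda_d\ll\eta^n\delta^{-2}.\tag{3}$$
The ball of radius $T$ contains $O(\prod_i\max(1,T/\lambda_i))$ points of $L^*$. Hence
$$\#\{w\in L^*:0<|w|\le T\}\ll\begin{cases}(\rho T)^n,&T\le\lambda_d,\\ T^d\det L,&T\ge\lambda_d.\end{cases}\tag{4}$$

## 3. The grid seen from the boundary

Fix a chart and a fine sequence of grids. Let $\Lambda_x=T_{x,\delta}L\in X$. Its underlying lattice is $\Gamma_{\nabla f(x)}$, where $\Gamma_p=b_\delta U_p(L-L)$.

**Lemma 5.** For measurable $E\subset D_+$ and $\phi\in C_c(X_0)$,
$$\int_E\phi(\Gamma_{\nabla f(x)})\,dx\to|E|\,\mu_0(\phi).$$

*Proof.* By absolute continuity and approximation in $L^1$, it suffices to prove $\int_B\phi(\Gamma_p)\,dp\to|B|\mu_0(\phi)$ for each cube $B$. We combine non-divergence with (T4), as in [KM2].

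Fix $0<\varepsilon<1$. The set $Y\subset X_0$ of lattices with no nonzero dual vector shorter than $\varepsilon$ is compact. Choose $R\ge1$ so that the error in (T4) is at most $\varepsilon$ on $Y$. Put
$$t_1=\delta/R,\qquad t_2=\delta^2R^n,\qquad \Gamma_p'=a_R^{-1}\Gamma_p.$$
Then $t_1^nt_2=\det L$. The dual vectors of $\Gamma'_p$ are
$$\big(t_1(w'+w_dp),\ t_2w_d\big),\qquad w=(w',w_d)\in L^*.$$

Suppose $p\in B$ and $\Gamma_p'\notin Y$. By (3), some nonzero $w\in L^*$ satisfies
$$|w'+w_dp|<\varepsilon/t_1\le2R\eta|w|,\qquad |w_d|<\varepsilon/t_2.$$
Since $\eta\to0$, eventually $|w|\asymp_B|w_d|$.

All $w$ with $|w|<\lambda_d$ lie in one linear hyperplane. If our $w$ is among them, then $(-p,1)$ is within $O_B(R\eta)$ of that hyperplane. Such $p\in B$ form a set of measure $o(1)$. By (4), the remaining $w$ account for a set of $p$ of measure
$$\ll_B\sum_{\lambda_d\le|w|\ll\varepsilon/t_2}\Big(\frac{\varepsilon}{t_1|w|}\Big)^n\ll_B\frac{\varepsilon^d\det L}{t_1^nt_2}=\varepsilon^d .$$

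Finally, $\Gamma_{p+(t_2/t_1)\xi}=a_RU_\xi\Gamma'_p$ and $t_2/t_1\to0$. Therefore
$$\int_B\phi(\Gamma_p)\,dp=\int_B\int_{[0,1]^n}\phi(a_RU_\xi\Gamma'_p)\,d\xi\,dp+o(1)=|B|\mu_0(\phi)+O_{B,\phi}(\varepsilon)+o(1).\qquad∎$$

The maps
$$u_s^H(\xi,y)=\big(\xi-s,\ y-Hs\cdot\xi+\tfrac12Hs\cdot s\big),\qquad s\in\mathbb R^n,$$
form a unipotent subgroup of $G$ preserving $\Pi_H$.

**Lemma 6.** Let $H$ be positive definite. If a probability measure $\nu$ on $X$ is invariant under all $u_s^H$ and projects to $\mu_0$, then $\nu=\mu$.

*Proof.* Fix $s\ne0$ and decompose $\nu$ into ergodic components for the flow $t\mapsto u^H_{ts}$. By (T3), almost every component projects to $\mu_0$. By (T5), such a component lives on one orbit of its stabilizer $S$.

The projection of this orbit has full measure in $X_0$. So the Lie algebra $\mathfrak s$ of $S$ maps onto $\mathfrak{sl}_d$. The kernel $\mathfrak s\cap\mathbb R^d$ is $\mathfrak{sl}_d$-invariant, and hence is $0$ or $\mathbb R^d$.

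If the kernel is $0$, then $\mathfrak s$ is the graph of a cocycle $\mathfrak{sl}_d\to\mathbb R^d$. By Whitehead's lemma this is a coboundary, so the identity component of $S$ fixes a point of $\mathbb R^d$. That is impossible, because $u_s^H$ moves every point. Thus $S=G$, and the component is $\mu$. ∎

**Proposition 7.** For measurable $E\subset D_+$ and $\phi\in C_c(X)$,
$$\int_E\phi(\Lambda_x)\,dx\to|E|\,\mu(\phi).$$

*Proof.* Use weak-* compactness in the dual of $L^1(D;C_0(X))$. Every subsequence has a further subsequence for which there are sub-probability measures $\nu_x$ on $X$ with
$$\int_D\Psi(x,\Lambda_x)\,dx\to\int_D\int_X\Psi(x,\Lambda)\,d\nu_x(\Lambda)\,dx\qquad\text{for all }\Psi\in L^1(D;C_0(X)).$$
By Lemma 5 and properness of $X\to X_0$, the measure $\nu_x$ projects to $\mu_0$ for almost every $x\in D_+$. In particular, it is a probability measure.

Fix $s\in\mathbb R^n$. The map $T_{x+\delta s,\delta}T_{x,\delta}^{-1}$ sends $(\xi,y)$ to
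$$\Big(\xi-s,\ \ y-\frac{\nabla f(x+\delta s)-\nabla f(x)}{\delta}\cdot(\xi-s)-\frac{f(x+\delta s)-f(x)-\delta\nabla f(x)\cdot s}{\delta^2}\Big).$$
By (1), it tends to $u_s^{H(x)}$ for almost every $x$. Since $\phi$ is uniformly continuous,
$$\phi(\Lambda_{x+\delta s})-\phi(u_s^{H(x)}\Lambda_x)\to0\quad\text{almost everywhere}.$$
Integrate against $\psi\in C_c(D)$, and translate the variable in the first term. In the limit,
$$\int\psi(x)\,\nu_x(\phi)\,dx=\int\psi(x)\,\nu_x(\phi\circ u_s^{H(x)})\,dx .$$
Taking countable dense sets of $s$ and $\phi$ shows that almost every $\nu_x$ is invariant under all $u_s^{H(x)}$. Lemma 6 gives $\nu_x=\mu$ almost everywhere on $D_+$. ∎

## 4. Proof of Theorem 1

Fix $k$. For a bounded facet $F$ of a polyhedral set $P$, put
$$\omega(F)=\sum_{F'\text{ a }k\text{-face of }F}\frac1{\#\{\text{facets of }P\text{ containing }F'\}} .$$
For a polytope, $\sum_F\omega(F)=f_k(P)$.

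Let $C$ be a closed convex set and $\Lambda$ a grid. Suppose the lowest point of $\operatorname{conv}(C\cap\Lambda)$ on the vertical axis is relatively interior to a bounded non-vertical facet $F$. Let $h(C,\Lambda)$ be the height of this point, and let $\Phi(C,\Lambda)=\omega(F)/|\pi F|$. Otherwise set both to zero. Define
$$c_{d,k}=\int_X\Phi(\Pi,\Lambda)\,d\mu,\qquad m_d=\int_Xh(\Pi,\Lambda)\,d\mu.\tag{5}$$

**Lemma 8.** Let $H$ be positive definite. For almost every $\Lambda$, the numbers $\Phi(\Pi_H,\Lambda)$ and $h(\Pi_H,\Lambda)$ are positive. They are the limits of $\Phi(C_j,\Lambda_j)$ and $h(C_j,\Lambda_j)$ whenever $\Lambda_j\to\Lambda$ and convex bodies $C_j$ converge locally to $\Pi_H$.

*Proof.* Let $P=\operatorname{conv}(\Pi_H\cap\Lambda)$. It contains all sufficiently high points of each vertical line. Only finitely many points of $\Pi_H\cap\Lambda$ lie in any region $y\le M(1+|x|)$. So $P$ is the epigraph of a convex function with finitely many affine pieces over each bounded set. Its facets are bounded, because the caps of $\Pi_H$ are bounded.

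By translation invariance of $\mu$, almost every $\Lambda$ has two properties: it misses $\partial\Pi_H$, and the vertical axis misses all affine subspaces of dimension at most $d-2$ spanned by its points. The axis then passes through the relative interior of a facet $F_0$, and both numbers are positive.

Write $\Lambda_j=\gamma_j\Lambda$ with $\gamma_j\to\mathrm{id}$ in $G$. Put $C'_j=\gamma_j^{-1}C_j$ and $P_j=\operatorname{conv}(C_j'\cap\Lambda)$. In any bounded set, $C'_j\cap\Lambda$ eventually equals $\Pi_H\cap\Lambda$.

Let $F$ be a facet of $P$. By convexity and local convergence, the caps cut from $C_j'$ by the hyperplane of $F$ are eventually uniformly bounded. Hence $F$ is eventually a facet of $P_j$. Apply this to the finitely many facets meeting $F_0$. The tangent cones of $P$ and $P_j$ then agree at every vertex of $F_0$, so $\omega(F_0)$ is the same in both. Applying $\gamma_j$ finishes the proof. ∎

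In a chart, let $g$ be the lower boundary function of $K_L$. Since $\rho\to0$, we have $K_L\to K$, and $g\to f$ uniformly near $\overline D$. For almost every $x$, let $F_x$ be the lower facet over $x$, and put
$$\Phi_L(x)=\frac{\delta^n\omega(F_x)}{|\pi F_x|}=\Phi(T_{x,\delta}K,\Lambda_x),\qquad h_L(x)=\frac{g(x)-f(x)}{\delta^2}=h(T_{x,\delta}K,\Lambda_x).$$
If $|D_+|>0$, choose $x$ uniformly in $D_+$, and choose $\Lambda$ independently with law $\mu$. By Proposition 7, $(x,T_{x,\delta}K,\Lambda_x)$ converges in distribution to $(x,\Pi_{H(x)},\Lambda)$. Lemma 8, the continuous mapping theorem and (2) give
$$(x,\Phi_L(x),h_L(x))\ \Longrightarrow\ \big(x,\ J(x)\Phi(\Pi,\Lambda),\ J(x)h(\Pi,\Lambda)\big).\tag{6}$$

It remains to control large values of $\Phi_L$ and the flat part of the boundary.

**Lemma 9.** We have
$$\lim_{M\to\infty}\limsup_L\int_{D\cap\{\Phi_L>M\}}\Phi_L=0\qquad\text{and}\qquad\int_{D_0}\Phi_L\to0.$$

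*Proof.* For a facet $F$ of $K_L$, let $w_F\in L^*$ be its primitive outer normal, and put $v_F=\delta^2w_F$. These vectors are distinct. If $V_F\ge1/n!$ is the volume of $F$ relative to the grid in its hyperplane, then
$$|F|=\delta^n|v_F|V_F,\qquad\sum_F|F|\le\operatorname{area}(\partial K).$$
By (T1), $\omega(F)\ll V_F^{(d-2)/d}\ll V_F$. In particular,
$$\delta^n\omega(F)\ll|F|/|v_F|.\tag{7}$$
Put $\beta=(d-2)/2$. For compact $C\subset\mathbb R^d$, Hölder's inequality gives
$$\delta^n\sum_{v_F\in C}\omega(F)\ll\Big(\sum_F|F|\Big)^{(d-2)/d}\Big(\delta^n\sum_{0\ne v\in C\cap\delta^2L^*}|v|^{-\beta}\Big)^{2/d}.$$
The lattice $\delta^2L^*$ has determinant $\delta^n$, and its covering radius tends to zero by (3). The last bracket is therefore a Riemann sum. By (4), its terms with $|v|\le t\le1$ contribute $O(t^{n-\beta})$. Hence
$$\limsup_L\ \delta^n\sum_{v_F\in C}\omega(F)\ll_K\Big(\int_C|v|^{-\beta}\,dv\Big)^{2/d}.\tag{8}$$

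The facets over $D$ have bounded slopes, so (7) gives $\Phi_L(x)\ll1/|v_{F_x}|$. Applying (8) to a ball of radius $O(1/M)$ about the origin proves the first assertion.

For the second, the first assertion reduces the problem to compact sets $Z\subset D_0$. The slopes of the facets over $x\in Z$ tend uniformly to $\nabla f(x)$, because limits of subgradients of $g$ are subgradients of $f$. Fix $a>0$. By (7), facets with $|v_F|>a$ contribute $O(1/a)$ to $\int_Z\Phi_L$. For the other facets over $Z$, the vector $v_F$ eventually lies in any prescribed neighbourhood of the compact null set
$$\{t(p,-1):p\in\nabla f(Z),\ 0\le t\le a\}.$$
By (8), they contribute $o(1)$. Now let $a\to\infty$. ∎

Applying (6) and Lemma 9 to a ball shows that $c_{d,k}<\infty$. For general $K$ and continuous $\psi$, they give
$$\int_D\psi(x,g(x))\,\Phi_L(x)\,dx\to c_{d,k}\int_D\psi(x,f(x))\,J(x)\,dx .$$
Spread the mass $\delta^n\omega(F)$ uniformly over each facet $F$ of $K_L$. By a partition of unity, these measures converge weakly to $c_{d,k}\Omega_K$. Their total mass is $\delta^nf_k(K_L)$.

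For $x\in D_+$, the hyperplane of $F_x$ converges to a hyperplane touching $K$ at a single point. So $\operatorname{diam}F_x\to0$. By Lemma 9, the facets with diameter above any fixed $\varepsilon>0$ carry total mass $o(1)$. Moving the mass of each $k$-face to a point of that face therefore does not change the limit. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

### The missed volume

**Lemma 10.** Suppose $f$ is $C^2$ with positive definite Hessian near $\overline D$. Let $\mathcal N$ be an open cone, not necessarily convex, containing $\pm(-\nabla f(x),1)$ for all $x\in\overline D$. Fix $M$. Suppose that $\rho\le M\delta$ and
$$\#\{w\in L^*\cap\mathcal N:0<|w|\le T\}\le MT^d\det L\quad\text{for all }T>0.$$
Then, for sufficiently small $\delta$ and uniformly in $L$ and $t\ge1$,
$$|\{x\in D:h_L(x)>t\}|\ll t^{-(d+1)/2}.$$

*Proof.* We may assume that $t$ is large. Since $g-f\to0$ uniformly, we may also assume that $\ell=t\delta^2$ is small. For a small fixed $c>0$, the parallelepiped
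$$\{(x+\xi,\ f(x)+\nabla f(x)\cdot\xi+\ell+\zeta):\ |\xi_i|\le c\sqrt\ell,\ |\zeta|\le\ell/2\}$$
lies in $K$. If $h_L(x)>t$, its centre is outside $K_L$. One of its $2^d$ orthants then contains no point of $L$. The flatness theorem gives a nonzero $w\in L^*$ with
$$|w'+w_d\nabla f(x)|\ll\ell^{-1/2},\qquad|w_d|\ll\ell^{-1}.$$
By (3), $\ell^{-1/2}\le2Mt^{-1/2}|w|$. So for large $t$ we have $w\in\mathcal N$ and $|w|\asymp|w_d|$. Each such $w$ accounts for a set of $x$ of measure $O((\ell^{1/2}|w|)^{-n})$. Summing over $w\in L^*\cap\mathcal N$ with $0<|w|\ll1/\ell$ gives $O(\ell^{-n/2-1}\det L)=O(t^{-(d+1)/2})$. ∎

Since $(d+1)/2>1$, the functions $h_L$ are uniformly integrable under these hypotheses. If the sequence is also fine, (6) yields $m_d<\infty$ and
$$\delta^{-2}\int_D\psi\,(g-f)\,dx\to m_d\int_D\psi J\,dx\qquad(\psi\in C(\overline D)).\tag{9}$$
For $L=r^{-1}\mathbb Z^d$, the hypotheses hold with $\mathcal N=\mathbb R^d$. A partition of unity and the identity $r^d\delta^2=r^\alpha$ give the volume formula.

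### The planar constants

Let $d=2$. Consider a non-vertical grid line of $\Lambda$ with primitive direction $(a,ap)$, $a>0$, and equation $y=px-p^2/2+t$. Its grid points have abscissae $p+a(\xi+\mathbb Z)$. The next parallel grid line is lower by $1/a$, and its grid points have abscissae $p+a(\xi'+\mathbb Z)$.

By the unfolding in Siegel's mean value formula, summing over grid lines and integrating over $\mu$ amounts to integrating against
$$\zeta(2)^{-1}a^2\,da\,dp\,dt\,d\xi\,d\xi',\qquad\xi,\xi'\in\mathbb R/\mathbb Z.$$
Here primitive vectors have intensity $\zeta(2)^{-1}a\,da\,dp$, and there are $a$ lines per unit height.

Let the chord cut by $\Pi$ have horizontal length $au$, so that $t=a^2u^2/8$. Put $S=8/a^3$. The next lower chord has horizontal length $a\sqrt{(u^2-S)_+}$, and
$$a^2\,da\,dt=\tfrac43S^{-8/3}\,dS\,d(u^2).$$

The line carries an edge of the hull exactly when its chord contains at least two grid points and the next lower chord contains none. To see that still lower lines need not be checked, use grid coordinates. For $j\ge1$, the triangle with vertices $(0,0),(1,0),(i,-j)$ meets height $-1$ in $[i/j,(i+j-1)/j]$, and this interval contains an integer.

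The two conditions depend separately on $\xi$ and $\xi'$. The first requires $u\ge1$. Their probabilities are
$$\min(1,u-1)\qquad\text{and}\qquad\int_0^1\mathbf 1[S>u^2-v^2]\,dv .$$

Changing $p$ translates the projection of the edge. So integrating the edge's contribution to $\Phi$ over $p$ gives $1$. Integrating its contribution to $h$ gives the area between the edge and the parabola. Thus
$$c_{2,0}=\frac4{3\zeta(2)}\int_1^\infty\!\!\int_0^1\tfrac35(u^2-v^2)^{-5/3}\min(1,u-1)\,2u\,dv\,du=\frac6{5\zeta(2)}\int_1^2\!\!\int_0^1\frac{dv\,du}{(u^2-v^2)^{2/3}},$$
where the last step is an integration by parts in $u$.

For the area, sum over the primitive segments in the chord and average over $\xi$. The result is
$$a^3\int_{-(u-1)/2}^{(u-1)/2}\Big(\frac{u^2}8-\frac{z^2}2-\frac1{24}\Big)dz=\frac2{3S}(u^3-2u+1).$$
Integrating in $S$ and then by parts in $u$ gives
$$m_2=\frac1{5\zeta(2)}\int_1^\infty\!\!\int_0^1\frac{3u^2-2}{(u^2-v^2)^{5/3}}\,dv\,du=\frac1{5\zeta(2)}\int_0^1\frac{\frac92z^{-2/3}-6+\frac32z^{4/3}}{(1-z^2)^{5/3}}\,dz,$$
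after substituting $v=uz$. By analytic continuation in the exponent of $1-z^2$, the last integral equals
$$\tfrac94\mathrm B(\tfrac16,-\tfrac23)-3\,\mathrm B(\tfrac12,-\tfrac23)+\tfrac34\mathrm B(\tfrac76,-\tfrac23)=\big(\tfrac{27}8-\tfrac34-\tfrac38\big)\mathrm B(\tfrac12,\tfrac13)=\tfrac94\mathrm B(\tfrac12,\tfrac13).$$
This proves Theorem 2. ∎

## 6. Proof of Theorem 3

For the vertex count we allow real $N$ and use induction on $d$.

For $m\in\mathbb Z^n$, put $t_i=e^{m_i}$ for $i\le n$, and $t_d=N/(t_1\cdots t_n)$. Call $\prod_{i\le n}[t_i,et_i)$ a *cell*. Dividing the $i$-th coordinate by $t_i$ sends the cell to $[1,e)^n$ and $\mathcal H_N^d$ to $\mathcal H_1^d$. It sends $\mathbb Z^d$ to $L=\prod_it_i^{-1}\mathbb Z$, for which
$$\delta=N^{-1/(d+1)},\qquad\rho\asymp1/\min_it_i.$$

Let $K=\mathcal H_1^d\cap[0,3]^d$. For small $\rho$, the lower facet hyperplanes of $K_L$ over a neighbourhood of $[1,e]^n$ are close to tangent hyperplanes. They cut caps from $\mathcal H_1^d$ that lie inside $K$. Hence $K_L$ and $\operatorname{conv}(\mathcal H_1^d\cap L)$ have the same lower boundary there. All vertices of the latter set are on its lower boundary.

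Here $f=1/(x_1\cdots x_n)$ and $\det H=d\,f^{d+1}$, so
$$\int_{[1,e)^n}J\,dx=d^{1/(d+1)}.$$

Put $Y=N^{1/(d+1)}\log\log N$, and call a cell *good* if $\min_{i\le d}t_i\ge Y$. Any sequence of good cells with $N\to\infty$ gives a fine sequence of grids. By Theorem 1, uniformly over good cells, the number of vertices over the cell is
$$(d^{1/(d+1)}c_{d,0}+o(1))\,N^{n/(d+1)}.$$
The good cells correspond to the integer points of a simplex. Their number is asymptotic to
$$\frac{(\log N-d\log Y)^n}{n!}\sim\frac{(\log N)^n}{(d+1)^n\,n!}.$$

Every other vertex has a coordinate equal to some integer $j\le3Y$. It is then a vertex of the corresponding slice $I(\mathcal H_{N/j}^{d-1})$. For $d=2$ a slice has one vertex, and for $d>2$ we use the induction hypothesis. The number of these vertices is
$$\ll\sum_{j\le3Y}(N/j)^{(d-2)/d}(\log N)^{d-2}\ll N^{n/(d+1)}(\log N)^{d-2}(\log\log N)^{2/d}.$$
This is negligible, and the first formula follows.

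Now let $d=2$. The points $(N_1,N_2)$ and $(N_2,N_1)$ are vertices of $I(\mathcal H_N^2)$ [ABCS, BB2]. Up to $O(1)$, therefore, $A_N$ is the area between this hull and the hyperbola over $[N_1,N_2]$.

Every cell meeting this interval has $\rho\ll\delta$. Also, $L^*=t_1\mathbb Z\times t_2\mathbb Z$ has at most $2T^2\det L$ vectors of length at most $T$ in the cone $\{w_1w_2>0\}$. By Lemma 10, each such cell contributes $O(N\delta^2)=O(N^{1/3})$. By (9), each good cell contributes $(2^{1/3}m_2+o(1))N^{1/3}$. There are $(\frac13+o(1))\log N$ good cells, all inside the interval, and $o(\log N)$ other cells meeting it. ∎

## 7. Proof of Theorem 4

We treat both counting problems at once. For a nonempty finite family $\mathcal S$ of finite sets, let $\sigma(\mathcal S)$ denote either $\log\#\mathcal S$ or $\max_{S\in\mathcal S}\#S$. Fix one of the two meanings.

Let $\mathcal V_r(K,\varepsilon)$ be the family of vertex sets of $r^{-1}\mathbb Z^d$-polytopes at Hausdorff distance less than $\varepsilon$ from $K$.

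**Proposition 11.** There is a constant $c_*<\infty$, depending only on $d$ and the meaning of $\sigma$, such that for every convex body $K$,
$$\lim_{\varepsilon\to0}\limsup_{r\to\infty}r^{-\alpha}\sigma(\mathcal V_r(K,\varepsilon))\le c_*\operatorname{as}(K),\tag{10}$$
and, for every $\varepsilon_0>0$,
$$\liminf_{r\to\infty}r^{-\alpha}\sigma(\{S\in\mathcal V_r(K,\varepsilon_0):S\subset K\})\ge c_*\operatorname{as}(K).\tag{11}$$

### 7.1. The constant

Let $W$ be bounded, open and convex, and let $\Gamma\in X_0$. The family $\mathcal S$ of subsets of $W\cap(z+\Gamma/r)$ in convex position satisfies
$$\sigma(\mathcal S)\le\big(O_d(\operatorname{vol}(W)^{n/(d+1)})+o(1)\big)r^\alpha,\tag{12}$$
uniformly in $z$. This follows from (T1) and (T2). Each equivalence class in (T2) has only polynomially many members in $W$, since an affine map is determined by the images of $d+1$ affinely independent points. Lower-dimensional sets extend to full-dimensional ones by adding at most $d+1$ points.

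Let $q(x)=|x|^2/2$ and
$$W_\varepsilon=\{(x,y):|x|<1,\ |y-q(x)|<\varepsilon\}.$$
An *$\varepsilon$-pattern* is a finite set $S\subset W_\varepsilon$ with the following property. Each $z\in S$ lies on the graph of an affine function $\ell_z$ such that $\ell_z\le q+\varepsilon$ on $\mathbb R^n$ and $S\setminus\{z\}$ is strictly above that graph.

Let $\operatorname{Pat}(\varepsilon,L)$ be the family of $\varepsilon$-patterns contained in the grid $L$. Define
$$c_*(\varepsilon)=\frac1{|B^n|}\sup_{\Gamma\in X_0}\ \limsup_{r\to\infty}\ r^{-\alpha}\max_z\sigma(\operatorname{Pat}(\varepsilon,z+\Gamma/r)),\qquad c_*=\lim_{\varepsilon\downarrow0}c_*(\varepsilon).$$
The limit exists by monotonicity, and it is finite by (12).

### 7.2. The upper bound

For bounded open $W$, put
$$\bar\sigma(W)=\lim_{\varepsilon\to0}\limsup_{r\to\infty}r^{-\alpha}\sigma(\{S\cap W:S\in\mathcal V_r(K,\varepsilon)\}).$$
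This set function is monotone and finitely subadditive. Let $\Theta(Z)$ be the infimum of $\sum_i\bar\sigma(W_i)$ over countable covers of $Z$ by bounded open sets. This is an outer measure, similar in spirit to Oberlin's affine Hausdorff measure [Ob].

Vertices of polytopes close to $K$ are close to the compact set $\partial K$. So the left side of (10) is at most $\Theta(\partial K)$. In a chart, write $\theta(E)$ for the $\Theta$-measure of the graph over $E$. It suffices to prove
$$\theta(E)\le c_*\int_EJ\,dx\qquad\text{for Borel sets }E\subset D.\tag{13}$$

*Null sets.* Let $O\subset D$ be open. Take a Whitney cover of $O$ by balls $B_i=B(x_i,t_i)$ whose triples lie in $O$ and have bounded overlap. Subtract from $f$ a supporting affine function at $x_i$. Call the result $f_i\ge0$, and let $h_i$ be its maximum on $\overline{B_i}$.

By convexity, $f_i\ge h_i$ on a half-space meeting $\overline{B_i}$, and hence on a fixed proportion of $\partial(2B_i)$. On this sphere the radial derivative of $f_i$ is at least $f_i/(2t_i)$. The divergence theorem, after mollification, gives
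$$h_i\ll t_i^{2-n}\Delta f(3B_i),$$
where the Laplacian $\Delta f$ is a finite positive measure on $D$. The graph over $B_i$ lies in a convex set of volume $O(t_i^nh_i)$. By (12) and Hölder's inequality,
$$\theta(O)\ll\sum_i\big(t_i^2\Delta f(3B_i)\big)^{n/(n+2)}\ll|O|^{2/(n+2)}\,\Delta f(D)^{n/(n+2)}.$$
Thus $\theta$ vanishes on null sets.

*Points $x\in D_0$.* Cover $B(x,t)$ by $O(M^{n-1})$ boxes with length $2t$ in a null direction of $H(x)$ and width $t/M$ in the other directions. By (1), on each box $f$ is within $O_x(t^2/M^2)+o(t^2)$ of an affine function. By (12),
$$\limsup_{t\to0}t^{-n}\theta(B(x,t))\ll_xM^{n-1}M^{-(n+1)n/(n+2)}=M^{-2/(n+2)}.$$
Since $M$ is arbitrary, $\theta(B(x,t))=o(t^n)$.

*Points $x\in D_+$.* Let $T$ be $T_{x,t}$ followed by the map (2). Then $TK\to\Pi$ as $t\to0$. The horizontal part of $T$ maps an ellipsoid $E_t$, centred at $x$, onto the unit ball. Its volume is $|E_t|=t^n|B^n|/J(x)$.

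Fix $\varepsilon<1/4$, and take $t$ small. For every polytope $P$ close enough to $K$, the lower boundary of $TP$ is within $\varepsilon$ of $q$ over the ball of radius $2$, and the upper boundary is far above it.

The vertices of $TP$ in $W_\varepsilon$ then form an $\varepsilon$-pattern. Indeed, let $\ell$ be a strictly supporting affine function at such a vertex. The concave quadratic $\ell-q$ exceeds $-\varepsilon$ at a point of the unit ball, and is at most $\varepsilon$ on the ball of radius $2$. If its maximum lay outside the larger ball, a unit step towards the maximum would increase it by at least $1/2$, which is impossible. So $\ell\le q+\varepsilon$ everywhere.

The grid $T(r^{-1}\mathbb Z^d)$ is a translate of $\Gamma/r'$, with $\Gamma\in X_0$ independent of $r$ and $(r')^\alpha=t^nr^\alpha$. Hence
$$\theta(E_t)\le\bar\sigma(T^{-1}W_\varepsilon)\le c_*(\varepsilon)|B^n|t^n=c_*(\varepsilon)J(x)|E_t|.$$

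*Conclusion.* Fix $\gamma>0$. At almost every $x$, the last two estimates and Lebesgue differentiation give arbitrarily small ellipsoids $E'$, centred at $x$ and of a shape depending only on $x$, with
$$\theta(E')\le\int_{E'}(c_*J+\gamma).$$
By Vitali's theorem, disjoint such ellipsoids cover almost all of $E$ inside any given open neighbourhood of $E$. Since $\theta$ vanishes on null sets, (13) follows.

### 7.3. The lower bound

We may assume $c_*>0$. Fix $0<c'<c_*$ and $0<\varepsilon,\gamma<1/100$. Choose $\Gamma\in X_0$, numbers $r_j\to\infty$ and grids $G_j=z_j+\Gamma/r_j$ such that
$$\sigma(\operatorname{Pat}(\varepsilon,G_j))\ge c'|B^n|R_j^n,\qquad R_j=r_j^{d/(d+1)}.\tag{14}$$
We will plant these patterns in $L=r^{-1}\mathbb Z^d$ for every large $r$.

Choose finitely many disjoint compact pieces of $\partial K$ carrying all but $\gamma$ of the mass of $\Omega_K$, each a graph over a compact set $E\subset D_+$. By Egorov's theorem we may take the first expansion in (1) to be uniform on each piece. We may also take $H$ to be nearly constant on it.

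After a volume-preserving change of coordinates of the form (2), each piece then has the following properties:

- $J\le1+\varepsilon$ on $E$.
- For all small $t$ and all $x\in E$, the lower boundary of $T_{x,t}K$ is within $\varepsilon$ of $q$ over the ball of radius $2$.

The grids remain fine in these coordinates. We first work on one piece.

*Step 1: planting one pattern.* Put $\lambda=1+6\sqrt\varepsilon$. Let $\tau$ be an affine map close enough to translation by $(0,3\varepsilon)$. For small $t$, every $x\in E$ and every $\varepsilon$-pattern $S$, we claim:

(a) $\tau S\subset T_{x,t}K$;

(b) for each $z\in S$, the cap $T_{x,t}K\cap\tau\{y\le\ell_z\}$ lies over the open ball of radius $\lambda$.

Consider first the exact translation. Then (a) holds with vertical margin $\varepsilon$. Write $\ell_z(\xi)-q(\xi)=c-|\xi-p|^2/2$. The pattern conditions give $c\le\varepsilon$ and $|p|<1+2\sqrt\varepsilon$. So $\ell_z+3\varepsilon\le q-4\varepsilon$ on the sphere $|\xi|=\lambda$, and (b) follows by convexity of the cap. The margins are uniform and the $\ell_z$ have bounded coefficients, so both claims persist for nearby $\tau$.

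Let $\mathcal U$ be a small open neighbourhood of the identity in $\mathrm{SL}_d(\mathbb R)$. The maps $\beta_j=r_jb_{R_j}$ lie in $\mathrm{SL}_d(\mathbb R)$ and tend to infinity. Put
$$O_j=\beta_j^{-1}\mathcal U\Gamma\subset X_0.$$
If $\Gamma_{\nabla f(x)}\in O_j$, then $T_{x,R_j\delta}L$ is a translate of $u\Gamma/r_j$ for some $u\in\mathcal U$. Thus $T_{x,R_j\delta}L=\tau G_j$, where $\tau$ has linear part $u$ and translation part $(0,3\varepsilon)+O(1/r_j)$.

If $\mathcal U$ is small and $j$ and $r$ are large, (a) and (b) apply. The single map $T_{x,R_j\delta}^{-1}\tau$ then copies every pattern in $\operatorname{Pat}(\varepsilon,G_j)$ into $K\cap L$, with all the associated caps lying over $B(x,\lambda R_j\delta)$. Call this ball *usable*.

*Step 2: most points have usable balls at many scales.* For every $j_0$, the set $\bigcup_{j\ge j_0}O_j$ has full measure. Indeed, if $Z$ is its complement, then (T3) gives
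$$0=\mu_0(Z\cap O_j)\to\mu_0(Z)\,\mu_0(\mathcal U\Gamma).$$

Fix an integer $M\ge5^n/\gamma$. We can successively choose finite sets $I_M,\dots,I_1$ of large indices such that:

- $R_{j'}\le\gamma R_j$ whenever $j\in I_m$, $j'\in I_{m'}$ and $m<m'$;
- the open set $O=\bigcap_{m\le M}\bigcup_{j\in I_m}O_j$ has measure greater than $1-\gamma$.

These choices do not depend on $r$. By Lemma 5, for all large $r$, the set
$$E_r=\{x\in E:\Gamma_{\nabla f(x)}\in O\}$$
has measure at least $(1-\gamma)|E|$. Each of its points is the centre of a usable ball with index in $I_m$, for every $m$.

*Step 3: packing.* We use a multiscale covering argument of Ornstein–Weiss type [OW]. At stage $m=1,\dots,M$, let $Z_m$ be the part of $E_r$ outside the $(1+\gamma)$-dilates of the balls already chosen.

By the $5r$-covering lemma, choose disjoint usable balls with centres in $Z_m$, indices in $I_m$, and total volume at least $5^{-n}|Z_m|$. The separation of scales makes them disjoint from the earlier balls.

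If $|Z_m|\ge\gamma|E|$ for all $m$, the chosen balls have total volume at least $|E|$. Otherwise their dilates cover measure at least $(1-2\gamma)|E|$. In both cases,
$$\sum_{\text{chosen balls}}|B^n|(\lambda R_j\delta)^n\ge(1-2\gamma)(1+\gamma)^{-n}|E|.\tag{15}$$

*Step 4: gluing.* Do this on every piece, and choose a pattern independently for each chosen ball. Let $S\subset K\cap L$ be the union of their copies.

The cap attached to a point of $S$ contains no other point of $S$. Within one pattern, this is the definition. For different balls on one piece, it follows from (b). For different pieces, it holds because each cap lies within $O(\delta)$ of its own piece.

Add a set $S_0\subset K\cap L$, chosen independently of the patterns, whose convex hull is within $\varepsilon_0$ of $K$ and whose distance from $\partial K$ is bounded below independently of $r$. For large $r$ it misses all the caps. The vertices of $\operatorname{conv}(S\cup S_0)$ outside $S_0$ are therefore exactly the points of $S$.

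Thus different choices give different polytopes, and the numbers of planted vertices add. For either meaning of $\sigma$, (14) and (15) bound the left side of (11) below by
$$c'\,\frac{1-2\gamma}{\lambda^n(1+\gamma)^n(1+\varepsilon)}\,(\operatorname{as}(K)-\gamma).$$
Letting $\gamma,\varepsilon\to0$ and $c'\to c_*$ proves Proposition 11. ∎

### 7.4. Conclusion

Set $\operatorname{as}(C)=0$ for lower-dimensional compact convex sets $C$. By (12), inequality (10) holds for these sets too.

The nonempty compact convex subsets of $K$ form a compact space. Affine surface area is upper semicontinuous on it, by [Lu] and the affine isoperimetric inequality. So the maximum $A(K)>0$ is attained.

Let $\mathcal K$ be a closed subset of this space. Covering it by finitely many neighbourhoods supplied by (10) shows that the vertex sets of the $r^{-1}\mathbb Z^d$-polytopes in $\mathcal K$ satisfy
$$\sigma\le\Big(c_*\max_{C\in\mathcal K}\operatorname{as}(C)+o(1)\Big)r^\alpha.\tag{16}$$
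Apply (16) to the whole space, and (11) to a maximizer. This gives both asymptotic formulas, with $s_d$ and $j_d$ the two values of $c_*$.

Theorem 1 for a ball gives $j_d\ge c_{d,0}>0$. Every nonempty subset of a vertex set is a vertex set, so $s_d\ge j_d\log2>0$.

Finally, let $\mathcal K$ consist of the sets at distance at least $\varepsilon$ from all maximizers. If it is nonempty, the maximum in (16) is strictly smaller than $A(K)$. This gives the exponential concentration and completes the proof of Theorem 4. ∎
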